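# The triangulation flip walk is polynomially slower than Aldous conjectured

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aldous conjectured that the flip walk on triangulations of a convex $n$-gon has relaxation time of order $n^{3/2}$. We disprove this: the relaxation time is at least $cn^{3/2+\varepsilon}$ for some $\varepsilon>0$. On the conjectured time scale, the rescaled height profile does not move at all. The obstruction applies to every reversible local dynamics on conditioned critical Galton–Watson trees whose offspring law has all moments finite. It yields corresponding bounds for nearest-neighbour interchanges on cladograms, flips of $p$-angulations, and split–merge dynamics on simply generated non-crossing partitions. The proof builds a slow observable from a hierarchy of parking processes on the tree.

## 1. Introduction

Uniform triangulations of a convex polygon [1] and the simply generated non-crossing partitions of Kortchemski and Marzouk [12] are coded by random plane trees. In the critical finite-variance case they converge to the same object, the Brownian triangulation. We study the dynamical question: how long do local moves take to change this macroscopic object?

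The *flip walk* on triangulations of a convex $n$-gon chooses a uniform diagonal and replaces it by the other diagonal of the surrounding quadrilateral. It is simple random walk on the associahedron. Write $t_{\rm rel}=1/(1-\lambda_2)$, where $\lambda_2$ is the second largest eigenvalue of the transition matrix.

**Conjecture (Aldous [1, 2]).** The flip walk has $t_{\rm rel}=\Theta(n^{3/2})$.

**Previous results.** The best known lower bound was $\Omega(n^{3/2})$, due to Molloy, Reed and Steiger [17]; see also [6, §5]. The successive upper bounds on the mixing time are:

- $O(n^5\log n)$, by McShine and Tetali [16];
- $O(n^3\log^3n)$, by Eppstein and Frishberg [9];
- $\widetilde O(n^2)$, by Alev, Frishberg, Sarantis and Tetali [5], who obtain the same bound for $t_{\rm rel}$.

Eppstein and Frishberg also showed that the edge expansion is $n^{-1/2}$ up to a logarithm, in agreement with the conjecture. Aldous [2] poses the same problem for branch rotations on cladograms, that is, leaf-labelled non-plane binary trees. For the nearest-neighbour interchange chain on cladograms, $t_{\rm rel}=O(n^4)$ is proved in [18].

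**New results.** Number the sides of the polygon $0,\dots,n-1$. Let $D_i(X)$ be the number of diagonals of a triangulation $X$ that separate side $i$ from side $0$. After division by $\sqrt n$, this profile is the discrete version of the Brownian excursion coding the Brownian triangulation.

**Theorem 1.**

(a) There are $c,\varepsilon>0$ such that the flip walk satisfies
$$t_{\rm rel}\ge c\,n^{3/2+\varepsilon}.$$

(b) For every $\eta>0$ there is $\varepsilon>0$ such that, for all large $n$ and all $s\le n^{3/2+\varepsilon}$, the stationary flip walk $(X_s)$ satisfies
$$\frac1n\sum_{i=1}^{n-1}\mathbb E\,|D_i(X_s)-D_i(X_0)|\le\eta\sqrt n .$$

Thus the conjecture fails even if logarithmic corrections are allowed. Since $t_{\rm mix}\ge(t_{\rm rel}-1)\log2$ [15, Ch. 12], the same lower bound holds for the mixing time.

Let $\mathbb{NC}_n$ be the lattice of non-crossing partitions of $\{1,\dots,n\}$. Two partitions are adjacent in its Hasse diagram if one is obtained from the other by splitting a block in two. The simply generated law $\mathbb P_n^w$ of [12] gives a partition probability proportional to $\prod_{\text{blocks }B}w(|B|)$. We set $w(0)=1$.

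**Theorem 2.** Each of the following chains has $t_{\rm rel}\ge cn^{3/2+\varepsilon}$ for some $c,\varepsilon>0$ and all large $n$.

(a) Any symmetric chain on $n$-leaf cladograms whose moves are nearest-neighbour interchanges, each made with probability $O(1/n)$.

(b) The flip walk on dissections of a convex polygon into $n$ faces with $p$ sides each, for fixed $p\ge3$.

(c) Simple random walk on the Hasse diagram of $\mathbb{NC}_n$.

In continuous time, the following holds for general weights.

(d) Suppose that, for some $\alpha,s>0$, the sequence $\xi(i)=\alpha s^iw(i)$ is a probability law with mean one, positive variance and all moments finite. Consider any chain that is reversible for $\mathbb P_n^w$ and moves by splits and merges, each at rate at most one. For large $n$, its spectral gap is at most $Cn^{-1/2-\varepsilon}$, where $C,\varepsilon>0$ depend only on $w$.

All these spectral bounds follow from Theorem 3 below. Our $\varepsilon$ is very small, and we do not determine the true exponent.

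**Idea of the proof.** Let local moves occur at rate one at each vertex of a tree. A path of length $\sqrt n$ then changes length by $\pm1$ at rate about $\sqrt n$. This suggests relaxation in time $\sqrt n$, or $n^{3/2}$ steps.

However, the length of a path can also be estimated from the subtrees of a given size that hang from it. Averaging such estimates over $J$ scales gives a substitute for length whose Dirichlet energy is smaller by a factor of order $1/J$. This alone gains a logarithm.

To gain a power, we iterate. The substitute still jumps when two large subtrees merge. But before they merge, the path between them must shrink. We spread the jump along that path, *measuring the path by the previous substitute for length*. A parking process performs this spreading. Each iteration halves the normalised energy and increases the length scale by only a constant factor.

Parking on trees was introduced by Lackner and Panholzer [14], and its study through the spinal decomposition appears in the work of Curien and Hénard [7]. We prove all the parking estimates that we need.

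## 2. Local dynamics on Galton–Watson trees

Fix an offspring law $\xi$ with mean one, variance $\sigma^2>0$ and all moments finite. **In Sections 2–6, $c$ and $C$ denote positive constants depending only on $\xi$.**

Let $T$ be a Galton–Watson tree with offspring law $\xi$, and let $|T|$ be its number of vertices. Put $p_n=\mathbb P(|T|=n)$. When $p_n>0$, write $\mathbb P_n,\mathbb E_n$ for conditioning on $|T|=n$. We consider only trees of positive probability.

For a plane tree $t$, let $t_v$ be the subtree rooted at $v$. The subtrees rooted at the children of the root are $t_1,\dots,t_d$. A set $A$ of vertices is *initial* if it contains the root and is closed under taking parents. Its boundary $\partial A$ consists of the vertices outside $A$ whose parent is in $A$.

An *$r$-local kernel* is a family of rates $q(s,s')\ge0$, indexed by pairs of distinct trees, with three properties.

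1. If $q(s,s')>0$, there are initial sets $S\subset s$ and $S'\subset s'$, called the *patterns*, with $|S|=|S'|\le r$, such that the subtrees rooted at $\partial S$ and at $\partial S'$ form the same multiset.
2. $\sum_{s'}q(s,s')\le1$.
3. $\mathbb P(T=s)\,q(s,s')=\mathbb P(T=s')\,q(s',s)$.

A *move at $v$* replaces $t_v$ by $s'$, and occurs at rate $q(t_v,s')$. The resulting chain is reversible for $\mathbb P$ and for every $\mathbb P_n$. The moves whose pattern contains a given vertex have total rate at most $r$. Define
$$\Gamma f(t)=\sum_{\text{moves }t\to t'}\text{rate}\cdot\big(f(t)-f(t')\big)^2 .$$
The spectral gap on trees of size $n$ is the infimum of $\mathbb E_n\Gamma f/(2\operatorname{Var}_nf)$.

**Theorem 3.** There is $\varepsilon=\varepsilon(\xi)>0$ with the following property. For every large $n$ with $p_n>0$, there is a function $f_n$ on trees of size $n$, invariant under reordering children, such that
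$$0\le f_n\le C\sqrt n,\qquad \operatorname{Var}_nf_n\ge1,$$
and, for every $r$ and every $r$-local kernel,
$$\mathbb E_n\Gamma f_n\le Cr^3n^{-1/2-\varepsilon}.$$

### Classical inputs

We use two standard facts.

**(F1)** The total size of $d$ independent copies of $T$ equals $l\ge1$ with probability at most $Cd\,l^{-3/2}$. Also $p_n\ge cn^{-3/2}$ whenever $p_n>0$, and $cs^{-1/2}\le\mathbb P(|T|\ge s)\le Cs^{-1/2}$ for $s\ge1$. These follow from the Otter–Dwass formula and the local limit theorem; see [11].

**(F2)** Under $\mathbb P_n$, the variable $n^{-3/2}\sum_{z\in T}\operatorname{depth}(z)$ converges in law to $2/\sigma$ times the area of a standard Brownian excursion [4, 10]. We use only that this limit is not constant.

### Marks

Fix an integer $K\ge1$ and an even integer $Q$, sufficiently large in terms of $\xi$. Our constants never depend on $Q$ or $K$. For $0\le k\le K$, put
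$$J=\log Q,\qquad L_k=Q^{6k},\qquad H_k=QL_k,\qquad \theta=2^{-8},\qquad \mu_k=\theta^k .$$

Independently for each vertex $v$ and each $k$, give $v$ a *$k$-mark* with probability $L_k^{-2}$. Let $e_k(v)$ be the indicator of this mark, and let $N_k(t)$ be the number of $k$-marks in $t$. Note that $N_0(t)=|t|$. From now on, trees are marked.

For each unordered pair $\{s,s'\}$ of unmarked trees with $q(s,s')>0$, fix patterns and a bijection between the vertex sets. Choose the bijection to map $S$ to $S'$ and to be an isomorphism on each hanging subtree. Moves carry the marks along these bijections. Since the marks are i.i.d., the marked dynamics is reversible. It conserves every $N_k(t)$.

For integers $j\ge1$,
$$\frac{c}{L_k\sqrt j}\le\mathbb P\big(N_k(T)\ge j\big)\le\frac{C}{L_k\sqrt j}.\tag{1}$$
Indeed, the conditional probability given $|T|$ is at most $\min(1,|T|/(jL_k^2))$ by Markov's inequality. It is at least $1/2$ when $|T|\ge8jL_k^2$, by Chebyshev's inequality. Now apply (F1).

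### The spine

Given a marked tree $u$, define a Markov chain $U_0=u,U_1,U_2,\dots$ with law $\mathbb P_u$ as follows. The tree $U_i$ has a new, freshly marked root, which has $d$ children with probability $d\xi(d)$. A uniformly chosen child carries $U_{i-1}$. The others carry independent marked copies of $T$, called *side trees*. The mean number of side trees per step is $\sigma^2$.

If $U_0$ is itself distributed as $T$, then for every $\Psi\ge0$,
$$\mathbb E\sum_{v\in T}\Psi\big(T_v,T_{\operatorname{parent}(v)},\dots,T\big)=\sum_{h\ge0}\mathbb E\,\Psi(U_0,\dots,U_h).\tag{2}$$
This is the usual spinal decomposition (cf. [3]). It holds because a pair $(t,v)$ receives weight $\mathbb P(T=t)$ on both sides.

For a non-root vertex $u$ of $t$, put $\omega(u)=|t_{\operatorname{parent}(u)}|-|t_u|$.

**Lemma 4.** For every function $\psi\ge0$ on marked trees,
$$\mathbb E_n\sum_{u\ne\text{root}}\omega(u)\psi(T_u)\le Cn^{3/2}\,\mathbb E\psi(T).$$
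Moreover, $\mathbb E_n\sum_z(1+\operatorname{depth}(z))\le Cn^{3/2}$.

*Proof.* The increments $\ell_i=|U_i|-|U_{i-1}|$ are i.i.d., and (F1) gives $\mathbb P(\ell_1=j)\le Cj^{-3/2}$. Let $\gamma(l)=\sum_{h\ge0}\mathbb P(\ell_1+\dots+\ell_h=l)$, which vanishes for $l<0$. Counting leaves with (2) gives $\xi(0)\gamma(l)\le(l+1)p_{l+1}$. Hence $\gamma(l)\le C(l+1)^{-1/2}$ for $l\geq0$.

By (2), the first expectation equals
$$p_n^{-1}\,\mathbb E\Big[\psi(T)\sum_{j\ge1}j\,\mathbb P(\ell_1=j)\,\gamma(n-|T|-j)\Big].$$
The second equals $\mathbb E_n\sum_v|T_v|=p_n^{-1}\sum_jjp_j\gamma(n-j)$. Both bounds follow because $\sum_{j=1}^mj^{-1/2}(m-j+1)^{-1/2}$ is bounded in $m$. ∎

## 3. A hierarchy of parking processes

For $1\le k\le K$, define
$$\varphi_k(t)=a_k\sqrt{\min(N_k(t),Q^2)},$$
where $a_k$ is chosen so that $\sigma^2\,\mathbb E\varphi_k(T)=\mu_k$. The *arrival* at the root of $t$ is
$$\beta_k(t)=a_ke_k(\text{root})+\sum_{i=1}^d\varphi_k(t_i)-\varphi_k(t).$$
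It is nonnegative by subadditivity.

Set $b_0\equiv1$. Recursively in $k$ and in the size of $t$, define
$$
\begin{aligned}
x_k(t)&=\Big(\beta_k(t)+\sum_ix_k(t_i)-b_{k-1}(t)\Big)^+,\\
b_k(t)&=\beta_k(t)+\sum_ix_k(t_i)-x_k(t).
\end{aligned}\tag{3}
$$

In words, an amount $\beta_k(t_v)$ arrives at each vertex $v$ and moves towards the root, parking as soon as it can. The capacity of $v$ is $b_{k-1}(t_v)$, the amount parked there at the previous level. The amount $b_k(t_v)$ parks at $v$, and the overflow $x_k(t_v)$ passes to its parent.

We have $0\le b_k\le b_{k-1}\le1$, and $x_k(t)=b_k(t)=0$ when $N_k(t)=0$. In particular,
$$0\le b_k\le\mathbf 1\{N_k\ge1\}\qquad(0\le k\le K).\tag{4}$$
Let $B_k(t)=\sum_{v\in t}b_k(t_v)$ be the total amount parked. Then $B_0(t)=|t|$, and telescoping gives
$$B_k=a_kN_k-\varphi_k-x_k\qquad(k\ge1).\tag{5}$$

**Notation.** When $k\ge1$ is fixed, we drop the index $k$ and write a subscript $-$ for level $k-1$. Thus $\mu=\theta\mu_-$ and $H_-=Q^{-5}L=Q^{-6}H$.

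The *busy cluster* $\mathcal C(t)$ is the set of vertices $v$ such that the overflow is positive at $v$ and at all its ancestors. If $x(t)=0$, both $\mathcal C(t)$ and $\partial\mathcal C(t)$ are empty. Summing (3) over an initial set $A$ gives
$$x(t)\ge\sum_{v\in A}(\beta-b_-)(t_v),\qquad\text{with equality for }A=\mathcal C(t).\tag{6}$$

Along the spine, put
$$Y_i=a\,e(\text{root of }U_i)+\sum_{\text{side trees }s\text{ of step }i}\varphi(s).$$
These variables are i.i.d., and
$$0\le\beta(U_i)=Y_i+\varphi(U_{i-1})-\varphi(U_i)\le Y_i.\tag{7}$$

The bound on $\mathbb E\beta(T)^2$ in the next lemma is the source of the gain.

**Lemma 5.** We have $a\le C\mu L/J$, and hence $\varphi\le aQ\le C\mu H/J$. Moreover,
$$\mathbb E\beta(T)\le\frac{C\mu}{JL},\qquad \mathbb E\beta(T)^2\le\frac{C\mu^2}{J},\qquad \mathbb E\beta(T)^3\le C\mu^3H,$$
$$\mu\le\mathbb EY_1\le2\mu,\qquad \mathbb EY_1^2\le C\mu^2H/J .$$
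If $N(u)=0$, then $\mathbb E_u\beta(U_1)\le C\mu/J$.

*Proof.* By (1),
$$\mathbb E\sqrt{\min(N(T),Q^2)}=\sum_{j=1}^{Q^2}\big(\sqrt j-\sqrt{j-1}\big)\,\mathbb P(N(T)\ge j)\ge cJ/L.$$
This bounds $a$. Criticality gives $\mathbb E\beta(T)=a/L^2$. Also $\mathbb EY_1=\mu+a/L^2$ and $\mathbb EY_1^2\le C(a^2/L^2+aQ\,\mathbb E\varphi(T))$.

Let $M$ be the second largest of $N(t_1),\dots,N(t_d)$, with $M=0$ if $d<2$. Since $\varphi(t)\ge\varphi(t_i)$ for every $i$,
$$\beta(t)\le a\,e(\text{root})+ad\sqrt{\min(M,Q^2)}.\tag{8}$$
For $t=T$, independence and (1) give $\mathbb P(M\ge j\mid d)\le Cd^2/(L^2j)$. Therefore
$$\mathbb E[(1+d)\beta(T)^2]\le Ca^2J/L^2\le C\mu^2/J.$$
The third moment bound follows from $\beta\le(1+d)aQ$.

If $N(u)=0$, the same tail bound for $M$ holds in $U_1$, since only side trees contribute. It gives $\mathbb E_u[\sqrt M\mid d]\le Cd^2/L^2$. By (8), $\mathbb E_u\beta(U_1)\le Ca/L^2\le C\mu/J$. ∎

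Next we show that every level supplies capacity at the expected rate, whatever the starting tree.

**Lemma 6.** For every $0\le k\le K$ and every marked tree $u$,
$$\mathbb P_u\Big(\sum_{i=1}^{H_k}b_k(U_i)\ge\frac{\mu_kH_k}4\Big)\ge\frac12 .$$

*Proof.* We use induction on $k$. The case $k=0$ is trivial.

By (7), $\sum_{i=1}^{H/2}\beta(U_i)\ge\sum_{i=1}^{H/2}Y_i-aQ$. By Lemma 5 and Chebyshev's inequality, with probability at least $1-C/J$,
$$\sum_{i=1}^{H/2}\beta(U_i)\ge\mu H/4.\tag{9}$$

Divide $(H/2,H]$ into $Q^6/2$ blocks of length $H_-$. Call a block *good* if the sum of $b_-(U_i)$ over it is at least $\mu_-H_-/4$. By induction and the Markov property, each block is good with conditional probability at least $1/2$ given the past. With probability at least $1-CQ^{-6}$, at least $Q^6/8$ blocks are good, and then
$$\sum_{H/2<i\le H}b_-(U_i)\ge\mu_-H/32\ge\mu H/4.\tag{10}$$

For large $Q$, both (9) and (10) hold with probability at least $1/2$. Assume they do. If $x(U_i)>0$ throughout $(H/2,H]$, then $b(U_i)=b_-(U_i)$ there, and (10) gives the claim. Otherwise $x(U_j)=0$ for some $j\in(H/2,H]$. Summing (3) then gives $\sum_{i=1}^jb(U_i)\ge\sum_{i=1}^j\beta(U_i)$, and (9) gives the claim. ∎

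## 4. Busy periods

Fix $k\ge1$. Define
$$y(t)=\sum_{v\in\mathcal C(t)}\beta(t_v),\qquad y_m(t)=y(t)\mathbf 1\{|t|\le m\}.$$
By (6), $x\le y$. For $1\le m\le\infty$, with $\infty-1=\infty$, put
$$\tau_m=\inf\{i\ge0:\ x(U_i)=0\text{ or }|U_i|>m\},\qquad V_i=Y_i+\sum_{\text{side trees }s\text{ of step }i}y_{m-1}(s).$$

**Lemma 7.** Suppose that $\sigma^2\,\mathbb Ey_{m-1}(T)\le\mu$. For a marked tree $u$, let $R=x(u)+\mu_-H_-/4$. Then
$$\mathbb E_u\tau_m\le\frac{16R}{\mu_-},\qquad \mathbb E_u\tau_m^2\le C\Big(\frac{R^2}{\mu^2}+\frac{R\,\mathbb EV_1^2}{\mu^3}\Big).$$

*Proof.* The $V_i$ are i.i.d. with mean at most $3\mu$. For $1\le i<\tau_m$, the side trees of step $i$ have size at most $m-1$. Hence (3) and (7) give
$$0<x(U_i)\le x(U_{i-1})+V_i-b_-(U_i).\tag{11}$$

Divide time into blocks of length $H_-$, and let $\chi_j$ indicate that block $j$ is good, as in Lemma 6. Put $\delta=\mu_-H_-/16$ and
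$$R_j=R+\sum_{i=1}^{jH_-}V_i-4\delta\sum_{l=1}^j\chi_l,\qquad \nu=\lceil\tau_m/H_-\rceil .$$
Then $\nu$ is a stopping time for the block filtration $(\mathcal F_j)$. By (11), $R_j>4\delta$ for $j<\nu$, so $R_{j\wedge\nu}\ge0$ for all $j$. Lemma 6 gives
$$\mathbb E_u[R_{j+1}-R_j\mid\mathcal F_j]\le3\mu H_--2\delta\le-\delta .$$
Thus $R_{j\wedge\nu}+\delta(j\wedge\nu)$ is a nonnegative supermartingale. It follows that
$$\mathbb E_u[\nu-j\mid\mathcal F_j]\le R_j/\delta\qquad\text{on }\{j\le\nu\}.\tag{12}$$
Taking $j=0$ proves the first bound.

For the second, we may assume $\mathbb EV_1^2<\infty$. The conditional second moments of the increments of $R_j$ are at most $v:=C(H_-\mathbb EV_1^2+\delta^2)$. On $\{j<\nu\}$, we get $\mathbb E_u[R_{j+1}^2-R_j^2\mid\mathcal F_j]\le-2\delta R_j+v$. Summing over $j$ yields
$$2\delta\,\mathbb E_u\sum_{j<\nu}R_j\le R^2+vR/\delta .$$
Since $\nu^2\le2\sum_{j<\nu}(\nu-j)$, (12) gives $\mathbb E_u\nu^2\le\delta^{-2}(R^2+vR/\delta)$. Multiply by $H_-^2$ and use $\delta\le R$. ∎

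**Lemma 8.** We have $\mathbb Ey(T)\le C\mu/J$ and $\mathbb Ey(T)^2\le C\mu^2H$. In particular, Lemma 7 applies for every $m\le\infty$.

*Proof.* We use induction on the size cutoff, starting from $y_0=0$. Suppose the hypothesis of Lemma 7 holds for some finite $m$. Write $\beta=\beta(T)$, $\zeta=y_{m-1}(T)$, $\zeta_i=y_{m-1}(T_i)$ and $Z=\sum_i\zeta_i$. On $\{|T|\le m\}$ we have $x(T)\le\beta+Z$. By (2) and Lemma 7, for every $\psi\ge0$,
$$
\begin{aligned}
\mathbb E\Big[\sum_{v\in\mathcal C(T)}\psi(T_v);\ |T|\le m\Big]
&=\mathbb E[\psi(U_0)\tau_m]\\
&\le\mathbb E\Big[\psi(T)\Big(\frac{16(\beta+Z)}{\mu_-}+4H_-\Big);\ |T|\le m\Big].
\end{aligned}\tag{13}
$$
Also, the one-step case of (2), together with (7), gives
$$\mathbb E\Big[\beta^j\sum_i\zeta_i^l\Big]\le\mathbb EY_1^j\cdot\mathbb E\zeta^l\qquad(j,l\in\{1,2\}).\tag{14}$$

*First moment.* Take $\psi=\beta$ in (13). Lemma 5 and (14) give
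$$\mathbb Ey_m(T)\le C\mu/J+32\theta\,\mathbb Ey_{m-1}(T).$$
By induction, $\mathbb Ey_m(T)\le2C\mu/J$. For large $Q$, this preserves the hypothesis of Lemma 7 at every step. Let $m\to\infty$.

*Second moment.* Take
$$\psi(t)=\Big(\beta(t)+\sum_iy(t_i)\Big)^2-\sum_iy(t_i)^2\ge0.$$
We have $y(t)=\beta(t)+\sum_iy(t_i)$ when $x(t)>0$, and $y(t)=0$ otherwise. Hence $y(t)^2=\sum_{v\in\mathcal C(t)}\psi(t_v)$.

Put $\Pi=\sum_{i\ne j}\zeta_i\zeta_j$. On $\{|T|\le m\}$, $\psi(T)$ equals $\beta^2+2\beta Z+\Pi$, a variable with mean at most $C\mu^2$. On the same event,
$$\psi(T)(\beta+Z)=\beta^3+3\beta^2Z+3\beta\Pi+2\beta\sum_i\zeta_i^2+Z\Pi .$$
The first three terms have mean at most $C\mu^3H$, by Lemma 5, (14) and $\beta\le(1+d)aQ$. The fourth has mean at most $4\mu\,\mathbb E\zeta^2$. The last has mean at most $C\,\mathbb E\zeta\,\mathbb E\zeta^2$, which is at most $\mu\,\mathbb E\zeta^2$ for large $Q$. So (13) gives
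$$\mathbb Ey_m(T)^2\le C\mu^2H+80\theta\,\mathbb Ey_{m-1}(T)^2 .$$
Since $80\theta<1/2$, induction and monotone convergence finish the proof. ∎

We now estimate a busy period that starts from zero overflow. Its mean length is small if the starting tree has no $k$-mark, but in general we only show that it is bounded. To compensate, we penalise marks of higher levels in advance. Define
$$W_k(t)=1+\sum_{j=k+1}^KJ^{\,j-k}\,\mathbf 1\{N_j(t)\ge1\}\qquad(0\le k\le K).$$
These weights are conserved by moves, and
$$W_k\le W_{k-1},\qquad W_k\,\mathbf 1\{N_k\ge1\}\le W_{k-1}/J.\tag{15}$$

**Lemma 9.** Suppose $x_k(u)=0$, and let $\rho=\inf\{i\ge1:x_k(U_i)=0\}-1$. Then
$$\mathbb E_u\sum_{i=1}^{\rho}W_k(U_i)\le\frac CJ\,W_{k-1}(u).$$

*Proof.* By (1), a step of the spine brings a new $j$-mark with probability at most $C/L_j$. If the first step brings no new $k$-mark, then $x(U_1)=0$ and $\rho=0$.

Take $m=\infty$. We have
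$$x(U_1)\le\beta(U_1)+\sum_{\text{side trees }s\text{ of step }1}y(s)\le V_1 .$$
By Lemmas 5 and 8, $\mathbb EV_1\le3\mu$ and $\mathbb EV_1^2\le C\mu^2H$. If $N(u)=0$, the same lemmas give $\mathbb E_ux(U_1)\le C\mu/J$.

On the event $\{\rho\ge1\}$, which has probability at most $C/L$, apply Lemma 7 starting from $U_1$. Since $H_-/L=Q^{-5}$, we obtain
$$\mathbb E_u\rho\le C\,\mathbf 1\{N_k(u)\ge1\}+C/J,\qquad \mathbb E_u\rho^2\le CH.\tag{16}$$

For $j>k$, let $\rho_j$ count the indices $1\le i\le\rho$ with $N_j(U_i)>N_j(u)$. Let $s\ge1$. If $\rho>s$, then $\rho_j\le\rho^2/s$. If $\rho\le s$ and $\rho_j>0$, then step one brings a $k$-mark and one of the first $s$ steps brings a $j$-mark. The steps are independent, so
$$\mathbb E_u\rho_j\le\frac{CH}s+Cs\Big(\frac1{L_j}+\frac{s}{LL_j}\Big).$$
The choice $s=LQ^{2(j-k)}$ gives $\mathbb E_u\rho_j\le CQ^{-(j-k)}$. Consequently,
$$\mathbb E_u\sum_{i=1}^\rho W_k(U_i)\le W_k(u)\,\mathbb E_u\rho+C\sum_{l\ge1}(J/Q)^l .$$
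The last sum is at most $C/J$. Now use (15) and (16). ∎

## 5. The energy contracts at every level

Define $\Gamma^+f$ like $\Gamma f$, but summing only over moves that decrease $f$. The following deterministic inequality is the key property of parking. Rearrangements inside the busy cluster cost nothing beyond the change in total capacity.

**Lemma 10.** For every marked tree $t$ and every $1\le k\le K$,
$$\Gamma^+x(t)\le2\,\mathbf 1\{N(t)\ge1\}\,\Gamma B_-(t)+2\sum_{u\in\partial\mathcal C(t)}\Big(\Gamma B_-(t_u)+r^3\,\mathbf 1\{N_-(t_u)\ge1\}\Big).$$

*Proof.* We may assume $x(t)>0$, so that $N(t)\ge1$. Write $\mathcal C=\mathcal C(t)$ and $G=aN-\varphi-B_-$. For every initial set $A$, telescoping gives
$$\sum_{v\in A}(\beta-b_-)(t_v)=G(t)-\sum_{u\in\partial A}G(t_u).\tag{17}$$
The function $aN-\varphi$ is conserved by moves. Consider a move $t\to t'$ at $v$, with pattern $S$.

*Case 1: $v\notin\mathcal C$.* Then $v$ lies in $t_u$ for a unique $u\in\partial\mathcal C$. The set $\mathcal C$ is still initial in $t'$, and the other boundary subtrees are unchanged. By (6) and (17),
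$$x(t)-x(t')\le|B_-(t)-B_-(t')|+|B_-(t_u)-B_-(t'_u)|.$$

*Case 2: $v\in\mathcal C$.* The set $A=\mathcal C\cup S$ is initial and contains the whole pattern. Its image in $t'$ is therefore initial, and has the same multiset of marked boundary subtrees. Applying (6) to this image, and using (17) and $\beta\ge0$, we get
$$x(t)-x(t')\le|B_-(t)-B_-(t')|+\sum_{z\in S\setminus\mathcal C}b_-(t_z).$$
Each $z\in S\setminus\mathcal C$ lies in $t_u$ for some $u\in S\cap\partial\mathcal C$. By (4), the square of the last sum is at most
$$r^2\sum_{u\in S\cap\partial\mathcal C}\mathbf 1\{N_-(t_u)\ge1\}.$$

Square the bounds in both cases and sum over the moves that decrease $x$. The moves whose pattern contains a given $u$ have total rate at most $r$, which gives the claim. ∎

**Proposition 11.** There is $C_*$, depending only on $\xi$, such that
$$\mathbb E\,\Gamma B_K(T)\le r^3(C_*/J)^K .$$

*Proof.* Let $I_k=\mathbb E[W_k(T)\,\Gamma B_k(T)]$. Moves preserve size, so $I_0=0$. For $k\ge1$, (5) gives $\Gamma B_k=\Gamma x_k$. Since $W_k$ is conserved, reversibility gives $I_k=2\,\mathbb E[W_k(T)\,\Gamma^+x_k(T)]$.

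Apply Lemma 10. By (15), its first term contributes at most $4I_{k-1}/J$. For the boundary terms, (2) and Lemma 9 show that for every $\psi\ge0$,
$$
\begin{aligned}
\mathbb E\Big[W_k(T)\sum_{u\in\partial\mathcal C(T)}\psi(T_u)\Big]
&=\mathbb E\Big[\psi(U_0)\,\mathbf 1\{x_k(U_0)=0\}\sum_{i=1}^\rho W_k(U_i)\Big]\\
&\le\frac CJ\,\mathbb E[\psi(T)W_{k-1}(T)].
\end{aligned}
$$
Finally, (1) gives
$$\mathbb E\big[W_{k-1}(T)\,\mathbf 1\{N_{k-1}(T)\ge1\}\big]\le C\sum_{j=k-1}^K\frac{J^{\,j-k+1}}{L_j}\le\frac C{L_{k-1}}\le\frac C{J^{k-1}} .$$
Thus $I_k\le(C/J)\big(I_{k-1}+r^3J^{-(k-1)}\big)$, where we may take $C\ge1$. By induction, $I_k\le r^3(2C/J)^k$. Since $W_K=1$, the proposition follows with $C_*=2C$. ∎

## 6. A slow approximation to depth

Take $Q$ large enough that $C_*/J\le\theta^2/2$. For large $n$, let $K$ be the largest integer with $H_K\le n^{1/16}$. Then
$$2^{-K}\le4n^{-\varepsilon},\qquad\text{where }\varepsilon=\frac{\log2}{96J}.\tag{18}$$
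In this section, unindexed symbols refer to level $K$.

Under $\mathbb P_n$, tag a uniform vertex $z$ of the marked tree. Moves carry the tag in the same way as the marks, so the extended dynamics is reversible. Let $P_z$ be the path from the root to $z$, including both ends. A non-root vertex $u$ belongs to $\partial P_z$ for exactly $\omega(u)$ choices of $z$. Lemma 4 therefore gives
$$\mathbb E_n\sum_{u\in\partial P_z}\psi(T_u)\le C\sqrt n\,\mathbb E\psi(T),\qquad \mathbb E_n|P_z|\le C\sqrt n.\tag{19}$$

Define
$$h(t,z)=aN(t)-\sum_{u\in\partial P_z}B(t_u)=a\sum_{v\in P_z}e(v)+\sum_{u\in\partial P_z}(\varphi+x)(t_u),\tag{20}$$
where the second equality follows from (5). Put $\hat h=h/(\mu\sqrt n)$.

**Proposition 12.** For every sufficiently large $Q$ and all $n\ge n_0(Q)$,
$$\mathbb E_n\Gamma\hat h\le Cr^3n^{-1/2-\varepsilon},\qquad \mathbb E_n\Big|\hat h-\frac{\operatorname{depth}(z)}{\sqrt n}\Big|\le\frac CJ .$$

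*Proof. Energy.* Consider a move $(t,z)\to(t',z')$ at $v$, with patterns $S,S'$.

If $v\notin P_z$, then $v$ lies in $t_u$ for a unique $u\in\partial P_z$, and $h$ changes by $B(t_u)-B(t'_u)$.

If $v\in P_z$, the initial sets $P_z\cup S$ and $P_{z'}\cup S'$ have the same marked boundary subtrees. Then $h$ changes by $\lambda-\lambda'$, where
$$\lambda=\sum_{u\in S\setminus P_z}b(t_u)$$
and $\lambda'$ is the same quantity for the reverse move. As in Lemma 10,
$$\lambda^2\le r^2\sum_{u\in S\cap\partial P_z}\mathbf 1\{N(t_u)\ge1\}.$$

Use $(\lambda-\lambda')^2\le\lambda^2+\lambda'^2$ and reversibility. Together with (19), Proposition 11 and (1), this yields
$$\mathbb E_n\Gamma h\le\mathbb E_n\sum_{u\in\partial P_z}\Big(\Gamma B(T_u)+2r^3\,\mathbf 1\{N(T_u)\ge1\}\Big)\le Cr^3\sqrt n\,(C_*/J)^K .$$
Divide by $\mu^2n=\theta^{2K}n$ and apply (18).

*Approximation.* Let $\Delta$ be the sum of $\varphi$ over the side trees attached to the strict ancestors of $z$, minus $\mu\operatorname{depth}(z)$. By (20),
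$$h-\mu\operatorname{depth}(z)=a\sum_{v\in P_z}e(v)+\sum_{u\in\partial P_z}x(T_u)+\sum_{u\text{ child of }z}\varphi(T_u)+\Delta .$$
The first three terms are nonnegative, and each has mean at most $C\mu\sqrt n/J$:

- for the first, use (19) and $a/L^2\le C\mu/J$;
- for the second, use (19) and Lemma 8;
- for the third, use $\varphi\le C\mu H/J$ and the fact that $z$ has fewer than one child on average.

Put $s_j=\mu(j+\sqrt n)/J$. When $z$ has depth $j$, we use the inequality $|\Delta|\le s_j+\Delta^8/s_j^7$. By (19), the mean of $s_{\operatorname{depth}(z)}$ is at most $C\mu\sqrt n/J$.

For the other term, apply (2) and drop the constraint on the total size. Along a spine of $j$ steps, $\Delta$ is a sum of $j$ centred i.i.d. variables, each with $L^8$ norm at most $C\mu H$. Its eighth moment is thus at most $Cj^4(\mu H)^8$. The contribution of this term is at most
$$\frac{C}{np_n}\sum_{j\ge0}\frac{j^4(\mu H)^8}{s_j^7}\le C\mu J^7H^8\sqrt n\sum_{j\ge0}(j+\sqrt n)^{-3}\le C\mu J^7,$$
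because $H^8\le\sqrt n$. For large $n$, this is at most $C\mu\sqrt n/J$. ∎

**Proof of Theorem 3.** Let $\Lambda=n^{-3/2}\sum_z\operatorname{depth}(z)$. By (F2), there is $\kappa=\kappa(\xi)>0$ such that $\inf_{s\in\mathbb R}\mathbb E_n|\Lambda-s|\ge2\kappa$ for all large $n$. Fix $Q$ so large that the approximation error in Proposition 12 is at most $\kappa$.

Let $\bar h$ be the conditional expectation of $\hat h$ given the unmarked, untagged tree. Then $\mathbb E_n|\bar h-\Lambda|\le\kappa$, and so
$$(\operatorname{Var}_n\bar h)^{1/2}\ge\mathbb E_n|\bar h-\mathbb E_n\bar h|\ge\kappa .$$
After any given move, the marks are again i.i.d. and the tag is again uniform. Jensen's inequality therefore gives $\mathbb E_n\Gamma\bar h\le\mathbb E_n\Gamma\hat h$. By (20), $0\le h\le aN$, so
$$0\le\bar h\le \frac{an}{L^2\mu\sqrt n}\le C\sqrt n.$$
The definition of $\bar h$ involves neither the order of children nor the kernel. Take $f_n=\bar h/\kappa$. ∎

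## 7. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Root the dual tree of a triangulation at side $0$. This identifies uniform triangulations with Galton–Watson trees for $\xi(0)=\xi(2)=1/2$, conditioned to have $2n-3$ vertices. Flips become rotations
$$((s_1,s_2),s_3)\longleftrightarrow(s_1,(s_2,s_3)).$$
Giving each rotation rate $1/2$ defines a $2$-local kernel. For one step of the stationary flip walk,
$$\mathbb E\big(f(X_1)-f(X_0)\big)^2=\frac2{n-3}\,\mathbb E_{2n-3}\Gamma f.\tag{21}$$
Part (a) follows from Theorem 3 and the variational formula for the spectral gap.

For (b), choose the vertex bijections to preserve the order of $s_1,s_2,s_3$. A tagged leaf then stays attached to the same side $i$ of the polygon, and its depth is $D_i+1$.

The marked and tagged walk $\widetilde X$ is reversible and also satisfies (21). Since $1-\lambda^s\le s(1-\lambda)$ for $\lambda\in[-1,1]$ and integers $s\ge1$, the spectral theorem and Proposition 12 give
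$$\mathbb E\big(\hat h(\widetilde X_s)-\hat h(\widetilde X_0)\big)^2\le Cs\,n^{-3/2-\varepsilon}.$$
This tends to zero uniformly for $s\le n^{3/2+\varepsilon/2}$. By the approximation in Proposition 12, the depth of the tag changes by at most $(C/J+o(1))\sqrt n$ in $L^1$. More than half of the vertices are leaves. Taking $Q$ large in terms of $\eta$, and renaming $\varepsilon/2$ as $\varepsilon$, proves (b). ∎

**Proof of Theorem 2(a).** An unrooted cladogram can be rooted at a fixed leaf, so it suffices to treat rooted ones. Order the children of each vertex of a uniform cladogram independently at random, and forget the labels. The result is a uniform plane binary tree.

Given the cladogram, rotation at a specified internal edge realises each of the two interchanges at that edge with probability $1/2$. The function $f_{2n-1}$ of Theorem 3 ignores the order of children, so it is a function of the cladogram. Its variance is at least one. The sum of its squared increments over all interchanges has mean $O(n^{-1/2-\varepsilon})$. Multiplying by the transition probability $O(1/n)$ proves the claim. ∎

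**Proof of Theorem 2(b).** Take $\xi(p-1)=1/(p-1)$ and $\xi(0)=1-\xi(p-1)$. A flip removes a diagonal and divides the resulting $(2p-2)$-gon into two $p$-gons in another way. In the dual tree, this rearranges a pattern of two vertices. There are at most $(p-1)(p-2)$ such moves at each vertex, so Theorem 3 applies as for triangulations. ∎

**Proof of Theorem 2(c) and (d).** We use the Dershowitz–Zaks bijection [8]. Number the vertices of a plane tree $0,\dots,n$ in depth-first order, and take the sets of siblings as the blocks. As observed in [12, §2.2], blocks of size $j$ correspond to vertices with $j$ children, so $\mathbb P_n^w$ corresponds to $\mathbb P_{n+1}$.

Among reversible chains with rates at most one, the Metropolis rates $\min(1,\mathbb P_n^w(P')/\mathbb P_n^w(P))$ maximise the Dirichlet form. It suffices to treat these.

Let $\{i_1<\dots<i_d\}$ be the block formed by the children of $v$. A non-crossing split separates a set $\{i_j,\dots,i_l\}$, with $2\le j\le l\le d$, from the rest of the block. In the tree, it regrafts the subtrees rooted at $i_j,\dots,i_l$ onto the rightmost leaf $z$ of the subtree rooted at $i_{j-1}$. Indeed, this operation preserves the depth-first order and produces the required sibling sets. It is a move at $v$ whose pattern is the path from $v$ to $z$. Its Metropolis rate depends only on the old and new subtrees at $v$.

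Put $r=\lceil n^{\varepsilon/10}\rceil$, with $\varepsilon$ from Theorem 3. Call a split and its reverse *short* if $d\le r$ and the pattern has at most $r$ vertices. There are at most $r^2$ short splits at $v$. There are also at most $r^2$ short merges, since each is determined by a child of $v$ and a vertex on the rightmost path below that child. After division by $2r^2$, the rates of the short moves form an $r$-local kernel. Their contribution to the Dirichlet form of $f_{n+1}$ is therefore at most
$$Cr^5n^{-1/2-\varepsilon}\le Cn^{-1/2-\varepsilon/2}.$$

A split that is not short requires a vertex with more than $r$ children, or a vertex whose rightmost descending path has at least $r$ vertices. By Lemma 4, and (F1) for the root, such a vertex exists with probability at most
$$Cn^{3/2}\Big(\sum_{j>r}\xi(j)+(1-\xi(0))^{r-1}\Big).$$
This decays faster than any power of $n$. Each partition has at most $n^2$ splits, and $0\le f_{n+1}\le C\sqrt n$. By reversibility, merges contribute the same amount as splits. So the moves that are not short contribute negligibly. This proves (d), with $\varepsilon/2$ in place of $\varepsilon$.

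For (c), take $w\equiv1$, so that $\xi(j)=2^{-j-1}$. A partition with $m$ blocks has at least $n-m$ splits. Kreweras complementation [13] reverses the lattice order and sends it to a partition with $n+1-m$ blocks, so it also has at least $m-1$ merges. Every degree in the Hasse diagram is thus at least $n-1$. With $f=f_{n+1}$, the gap of simple random walk is at most
$$\frac{\sum_{\text{edges }\{P,P'\}}(f(P)-f(P'))^2}{\min_s\sum_P\deg(P)\,(f(P)-s)^2}\le\frac{Cn^{-1/2-\varepsilon/2}}{n-1}.$$
This proves (c). ∎

Together with [5], Theorem 1 places the relaxation time of the flip walk between $cn^{3/2+\varepsilon}$ and $\widetilde O(n^2)$. The exact exponent remains open.

## References

1. D. Aldous, Triangulating the circle, at random, *Amer. Math. Monthly* 101 (1994), 223–233.
2. D. Aldous, Mixing times for the branch-rotation chain on cladograms (or the triangulation walk), in *Some Open Problems* (2003), stat.berkeley.edu/~aldous/Research/OP.
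3. D. Aldous, Asymptotic fringe distributions for general families of random trees, *Ann. Appl. Probab.* 1 (1991), 228–266.
4. D. Aldous, The continuum random tree III, *Ann. Probab.* 21 (1993), 248–289.
5. V. L. Alev, D. Frishberg, M. Sarantis and P. Tetali, Faster mixing for triangulations via transport flows, arXiv:2605.02067; conference version in ICALP 2026.
6. S. M. Cioabă and V. Gupta, A lower bound for the smallest eigenvalue of a graph and an application to the associahedron graph, arXiv:2210.08516.
7. N. Curien and O. Hénard, The phase transition for parking on Galton–Watson trees, *Discrete Analysis* (2022).
8. N. Dershowitz and S. Zaks, Ordered trees and non-crossing partitions, *Discrete Math.* 62 (1986), 215–218.
9. D. Eppstein and D. Frishberg, Improved mixing for the convex polygon triangulation flip walk, ICALP 2023, *LIPIcs* 261, 56:1–56:17.
10. S. Janson, The Wiener index of simply generated random trees, *Random Structures Algorithms* 22 (2003), 337–358.
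11. S. Janson, Simply generated trees, conditioned Galton–Watson trees, random allocations and condensation, *Probab. Surveys* 9 (2012), 103–252.
12. I. Kortchemski and C. Marzouk, Simply generated non-crossing partitions, arXiv:1503.09174.
13. G. Kreweras, Sur les partitions non croisées d'un cycle, *Discrete Math.* 1 (1972), 333–350.
14. M.-L. Lackner and A. Panholzer, Parking functions for mappings, *J. Combin. Theory Ser. A* 142 (2016), 1–28.
15. D. A. Levin and Y. Peres, *Markov Chains and Mixing Times*, 2nd ed., AMS, 2017.
16. L. McShine and P. Tetali, On the mixing time of the triangulation walk and other Catalan structures, in *Randomization Methods in Algorithm Design*, DIMACS Ser. 43, 147–160.
17. M. Molloy, B. Reed and W. Steiger, On the mixing rate of the triangulation walk, in *Randomization Methods in Algorithm Design*, DIMACS Ser. 43, 179–190.
18. D. A. Spade, R. Herbei and L. S. Kubatko, A note on the relaxation time of two Markov chains on rooted phylogenetic tree spaces, *Statist. Probab. Lett.* 84 (2014), 247–252.
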